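\documentclass[11pt,a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathsf H}
\newcommand{\II}{\mathsf I}
\newcommand{\EE}{\mathsf E}
\newcommand{\pt}{\mathbf p}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title{\textbf{Sharp fractal maximal estimates for the half-wave propagator in four dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
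\maketitle

\begin{abstract}
We show that every $\alpha$-dimensional measure $\mu$ on $\R^4$ satisfies
\[
\Bigl\|\sup_{0<t<1}|e^{it\sqrt{-\Delta}}f|\Bigr\|_{L^2(\mu)}\le C\norm f_{H^s(\R^4)},
\qquad s>\max\Bigl\{\frac{4-\alpha}2,\frac{6-\alpha}4\Bigr\}.
\]
The threshold is sharp for all $0<\alpha\le4$. This proves the conjecture of Barcel\'o, Bennett, Carbery and Rogers on divergence sets of the wave equation in four space dimensions, for all Sobolev exponents.
\end{abstract}

\section{Introduction}
\subsection{Background and main results}

For a Schwartz function $f$ on $\R^d$, write
\[
U(t)f(x)=(2\pi)^{-d}\int_{\R^d}e^{i(x\cdot\xi+t|\xi|)}\widehat f(\xi)\dd\xi,
\qquad \M f(x)=\sup_{0<t<1}|U(t)f(x)|.
\]
The $H^s\to L^q$ theory of $\M$ with respect to Lebesgue measure is now complete. Rogers and Villarroya \cite{RV} found the thresholds. Cho, Lee and Li \cite{CLL} reached them for all $2<q<\infty$ but one, and An, Li and Wang \cite{ALW} treated the last exponent.

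These estimates give $U(t)f\to f$ almost everywhere when $s>1/2$. They do not tell us how small the exceptional set is. Let $\mathcal D_d(s)$ be the supremum, over $f\in H^s(\R^d)$, of the Hausdorff dimension of the set where $U(t)f(x)$ fails to converge to $f(x)$ as $t\to0$. Pointwise values are defined by summing the Littlewood--Paley series. A conjecture originating with Barcel\'o, Bennett, Carbery and Rogers \cite{BBCR}, stated in \cite[Conjecture~1.1]{HKL}, predicts that for $d\ge3$
\begin{equation}\label{eq:conj}
\mathcal D_d(s)=\max\{d+2-4s,\ d-2s\},\qquad \tfrac12<s\le\tfrac d2 .
\end{equation}
The open part is the upper bound.

The function $\mathcal D_2$ was determined in \cite{BBCR}, and Ham, Ko and Lee \cite{HKL} proved \eqref{eq:conj} for $d=3$. For $d\ge4$, the fractal Strichartz estimates of Cho, Ham and Lee \cite{CHL} give \eqref{eq:conj} when $s\ge(d+1)/4$. Further upper bounds come from the work of Luc\`a and Rogers \cite{LR} and Harris \cite{Ha}. Recently Du, Harris and Li \cite{DHL} verified the conjecture in a very small additional range of $s$; see also \cite{XW}. We prove the whole conjecture for $d=4$.

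Call a positive measure $\mu$ on the unit ball \emph{$\alpha$-dimensional} if $\mu(B(x,r))\le r^\alpha$ for all $x$ and $r$.

\begin{theorem}\label{thm:main}
Let $0<\alpha\le4$ and $s>\max\{(4-\alpha)/2,(6-\alpha)/4\}$. Then every $\alpha$-dimensional measure $\mu$ on $\R^4$ satisfies
\[
\norm{\M f}_{L^2(\mu)}\le C_{\alpha,s}\norm f_{H^s(\R^4)} .
\]
\end{theorem}

The estimate fails below this threshold; see Appendix~\ref{app}. We make no claim at the threshold itself.

\begin{corollary}\label{cor:div}
Let $f\in H^s(\R^4)$ with $1/2<s\le2$. Then $U(t)f(x)\to f(x)$ as $t\to0$ outside a set of Hausdorff dimension at most $\max\{6-4s,4-2s\}$.
\end{corollary}

For data of finite energy the exceptional set therefore has dimension at most $2$, where \cite{CHL} gives $5/2$. We also obtain the sharp decay of conical averages in $\R^5$. The analogous results in $\R^3$ and $\R^4$ are due to Erdo\u gan \cite{Er} and to Cho, Ham and Lee \cite{CHL}.

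\begin{corollary}\label{cor:cone}
If $\mu$ is an $\alpha$-dimensional measure on $\R^5$ with $0<\alpha\le4$, then for $R\ge1$ and $\eps>0$,
\[
\int_{1\le|\xi|\le2}|\widehat\mu(R\xi,R|\xi|)|^2\dd\xi\le C_\eps R^{-\min\{\alpha,(\alpha+2)/2\}+\eps}.
\]
\end{corollary}

All three statements follow from one weighted inequality. Set
\[
\gamma=\frac{\alpha-2}2 .
\]

\begin{proposition}\label{prop:main}
Let $2<\alpha<4$ and $R\ge1$. Let $\mu$ be a measure on a ball of radius $R$ in $\R^4\times\R$ that gives mass at most $r^\alpha$ to each ball of radius $r\ge1$. If $\widehat f$ is supported in $\{1/2\le|\xi|\le2\}$, then for every $\eps>0$,
\[
\int|U(t)f(x)|^2\dd\mu(x,t)\le C_\eps R^{\gamma+\eps}\norm f_{L^2}^2 .
\]
\end{proposition}

The proof runs as follows. From a counterexample we extract a random point together with a random light ray through it, and we record the entropy of this pair at all anisotropic scales. At a typical scale the entropy has four growth rates: $\nu$ along the ray, $\sigma$ across it, $\zeta$ in the thin direction of a wave packet, and $m$ in the angle. Fourier analysis bounds the weighted norm in terms of such rates.

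Those bounds alone allow the pattern $\zeta=\nu$, $\sigma=m=3\nu$, which a subring of $\R$ of intermediate dimension would produce. We exclude it quantitatively by slicing down to the plane and using the Furstenberg set theorem of Ren and Wang \cite{RW}, which builds on work of Orponen and Shmerkin \cite{OS}. This gives differential inequalities for the entropy. Integrating them along suitable paths in the space of scales leads to a contradiction.

Several devices are borrowed. The distinction between broad and narrow scales is due to Bourgain and Guth \cite{BG}, and our use of enlarged blocks with lower-dimensional decoupling follows Du and Zhang \cite{DZ}. Optimization over a Lipschitz entropy profile comes from Keleti and Shmerkin \cite{KS}. Multi-parameter profiles of point--line pairs were used by Cohen, Pohoata and Zakharov \cite{CPZ}. The treatment of gaps in Section~\ref{sec:low} imitates Schnirelmann's inequality for sumsets.

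\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes conventions and collects the outside tools. Section~\ref{sec:profile} turns a counterexample into an entropy profile. Section~\ref{sec:local} proves local inequalities for the profile, and Section~\ref{sec:growth} integrates them. Section~\ref{sec:proof} completes the proofs.

\subsection{AI usage}

This manuscript, including its proofs, was produced by an AI system. It has not been refereed.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and null coordinates}

We write $A\lesssim B$ for $A\le CB$. The \emph{essential closure} of a measurable subset of $\R$ is the support of Lebesgue measure restricted to it.

From now until Section~\ref{sec:sobolev}, the letter $x=(t,y,z)\in\R\times\R^3\times\R$ denotes a space-time point. For $\omega\in\R^3$ put
\begin{equation}\label{eq:L}
y_\omega=y-t\omega,\qquad z_\omega=z-\omega\cdot y+\tfrac12t|\omega|^2,\qquad L_\omega x=(t,y_\omega,z_\omega).
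\end{equation}
Then $L_{\omega+\eta}=L_\eta L_\omega$, and the light rays of direction $\omega$ are the lines on which $y_\omega$ and $z_\omega$ are constant. After a finite decomposition and a linear change of variables, it suffices to prove Proposition~\ref{prop:main} for
\[
Eg(x)=\int e^{i\xi z_\omega}g(\xi,\omega)\,\xi^3\dd\xi\dd\omega,
\qquad \operatorname{supp}g\subset[1,2]\times B(0,1).
\]
Norms and inner products of $g$ refer to $\xi^3\dd\xi\dd\omega$. The maps $L_\omega$ and $(t,y,z)\mapsto(r^2t,ry,z)$ are symmetries of $E$, corresponding to translations and dilations of $\omega$.

We use cone decoupling \cite[Theorem~1.2]{BD} in the following form. Let $n\in\{4,5\}$. Suppose the functions $f_\tau$ have Fourier support in the $O(K^{-2})$-neighborhoods of boundedly overlapping $K^{-1}$-sectors of the truncated cone in $\R^n$. Then
\begin{equation}\label{eq:BD}
\Bigl\|\sum f_\tau\Bigr\|_{L^4}^2\le C_\eps K^{(n-4)/2+\eps}\sum\norm{f_\tau}_{L^4}^2 .
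\end{equation}

\subsection{Entropy along a sequence of scales}\label{sec:entropy}

The parameter $\delta$ runs through a sequence tending to $0$, and we pass to subsequences freely. Random vectors depend on $\delta$ and have size at most $\delta^{-o(1)}$. We write $[A]_c$ for the grid cube of side $\delta^c$ containing $A$. Inside an entropy, $A$ stands for $[A]_1$.

The symbols $\HH$ and $\II$ denote the limits of Shannon entropy and mutual information divided by $\log(1/\delta)$. We say that $A$ \emph{determines} $A'$ if $\HH(A'\mid A)=0$, and that they are \emph{independent} if $\II(A;A')=0$.

A discrete variable $A$ is \emph{uniform} if each of its values has probability $\delta^{\HH(A)+o(1)}$. Any $N$ variables with $\delta^{-O(1)}$ values become uniform after conditioning on an event of probability $(\log1/\delta)^{-O(N)}$. To see this, pigeonhole the $N$ probabilities dyadically to obtain an event of probability $\pi$. Then repeatedly delete any value that retains less than a fraction $\pi/(2N)$ of its original mass. At most half of the event is lost.

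This operation does not change the entropy of a variable that was already uniform. Letting $N\to\infty$ slowly, we apply it whenever new variables are introduced, to all their joint discretizations at a set of scales that becomes dense. Other scales are rounded to this set. Entropies are then logarithms of cardinalities, and the bound $\HH([A]_c\mid A')\ge\sigma c$ for all $c$ is a Frostman condition on every fiber of $A'$. Every statement below may be conditioned on one further variable.

Finally, suppose some entropy identities hold with error $o(h)$ on a sequence of intervals of scales of lengths $h\to0$. Letting $h$ tend to $0$ slowly with $\delta$, and taking $\delta^h$ as the new $\delta$, makes them exact. We call this \emph{magnification}.

\subsection{Two incidence inequalities}

A nonempty set of $\delta$-cubes is a $(\delta,\nu,C)$-set if each ball of radius $r\ge\delta$ contains at most a fraction $Cr^\nu$ of it. Tubes are treated as cubes in the space of lines. The next result is \cite[Theorem~4.1]{RW}, after point--line duality.

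\begin{theorem}[Ren--Wang]\label{thm:RW}
For $0<\nu\le1$, $0<a\le2$ and $\eps>0$ there is $\eta>0$ such that the following holds for small $\delta$. Suppose each tube of a $(\delta,a,\delta^{-\eta})$-set of tubes in the unit square carries a $(\delta,\nu,\delta^{-\eta})$-set of about $N$ squares. Then the total number of distinct squares is at least $N\delta^{-\min\{a,(\nu+a)/2,1\}+\eps}$.
\end{theorem}

\begin{lemma}\label{lem:plane}
Let $t,y,\omega$ be real random variables, and put $\pt=(t,y)$ and $\ell=(\omega,y-t\omega)$. Suppose $\nu,m>0$ and
\[
\HH([t]_c\mid\ell)\ge\nu c,\qquad \HH([\omega]_c\mid\pt)\ge mc\qquad(0\le c\le1).
\]
Then $\II(\pt;\ell)\ge\min\{1,\nu+m\}$.
\end{lemma}

\begin{proof}
Let $a=\inf_{0<c\le1}\HH([\ell]_c)/c\ge m$ and $b=\min\{a,(\nu+a)/2,1\}$. Theorem~\ref{thm:RW} at scale $\delta^c$ gives $\II([\pt]_c;[\ell]_c)\ge bc$. Since $\HH([\ell]_c\mid[\pt]_c)\ge mc$, it follows that $a\ge b+m$. Hence either $b=1$, or $b=(\nu+a)/2\ge(\nu+b+m)/2$, in which case $b\ge\nu+m$. Now take $c=1$.
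\end{proof}

For $\sigma,m\in[0,3]$ define
\[
\Theta(\sigma,m)=\begin{cases}\min\{1,\sigma+m-2\},&\lceil\sigma\rceil+\lceil m\rceil\ge4,\\0,&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:hyper}
Let $y,\omega\in\R^3$ and $z\in\R$ be random, and put $\pt=(y,z)$ and $\ell=(\omega,z-\omega\cdot y)$. If $\HH([y]_c\mid\ell)\ge\sigma c$ and $\HH([\omega]_c\mid\pt)\ge mc$ for $0\le c\le1$, then $\II(\pt;\ell)\ge\Theta(\sigma,m)$.
\end{lemma}

\begin{proof}
If $\lceil\sigma\rceil+\lceil m\rceil>4$, replace $\sigma$ by $4-\lceil m\rceil$, which leaves $\Theta=1$. So we may assume $i<\sigma\le i+1$ and $2-i<m\le3-i$ with $i\in\{0,1,2\}$.

We slice as in Marstrand's theorem. Rotate $y$ and $\omega$ by the same random rotation, and let $Z_1=(y_j)_{j\le i}$ and $Z_2=(\omega_j)_{i<j\le2}$. Take two independent samples of $y$ given $\ell$. They have the same $[Z_1]_1$ and the same $[y_3]_c$ with probability at most
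\[
\delta^{-o(1)}\sum_{\delta\le r\le1\ \mathrm{dyadic}}r^\sigma(\delta/r)^i\min\{1,\delta^c/r\}\le\delta^{i+(\sigma-i)c-o(1)}.
\]
Fix a rotation for which this bound and its analogue for $\omega$ hold at all dyadic scales. Such bounds survive uniformization. Since $\HH(Z_1)\le i$ and $\HH(Z_2)\le2-i$, we obtain
\[
\HH([y_3]_c\mid Z_1,\ell)\ge(\sigma-i)c,\qquad \HH([\omega_3]_c\mid Z_2,\pt)\ge(m-2+i)c .
\]
Let $z'=z-\sum_{i<j\le2}\omega_jy_j$. Given $(Z_1,Z_2)$, the point $\pt$ determines $(y_3,z')$, and $\ell$ determines $(\omega_3,z'-\omega_3y_3)$. Lemma~\ref{lem:plane} gives $\II(\pt;\ell\mid Z_1,Z_2)\ge\min\{1,\sigma+m-2\}$. Conditioning on a function of $\pt$ and a function of $\ell$ cannot increase their mutual information, so the lemma follows.
\end{proof}

\section{From waves to entropy profiles}\label{sec:profile}
\subsection{Profiles}

Let
\[
\mathcal A=\{(u,v,w,l)\in[0,2]^3\times[0,1]:\ v\le u+l,\ w\le v+l\}.
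\]
Consider a bounded random pair $(x,\omega)$ and a point $p=(u,v,w,l)\in\mathcal A$. The \emph{cell} $C_p$ consists of the cube $[\omega]_l$, with center $\omega_0$, together with $[t]_u$, $[y_{\omega_0}]_v$ and $[z_{\omega_0}]_w$. By \eqref{eq:L}, the inequalities defining $\mathcal A$ ensure that moving $\omega_0$ by $O(\delta^l)$ changes the shape of a cell only by a bounded factor. Hence $(C_p,C_q)$ and $C_{p\vee q}$ determine each other, where $\vee$ is the coordinatewise maximum.

The \emph{profile} $F(p)=\HH(C_p)$ is therefore Lipschitz and nondecreasing, and
\begin{equation}\label{eq:sub}
F(p'\vee q)-F(p')\le F(p\vee q)-F(p)\qquad(p\le p').
\end{equation}
In words, an increment in some variables can only decrease when the other variables increase. The four partial derivatives are at most $1,3,1,3$.

Wave packets have the shapes
\[
P(u,l)=(u,u+l,u+2l,l),\qquad u,l\ge0,\quad u+2l\le2.
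\]
The function $G(p)=F(2,2,2,l)-F(p)$ is the entropy of $[x]_2$ given $C_p$. By \eqref{eq:sub} it is nonincreasing in every variable. Define
\begin{equation}\label{eq:V}
\begin{gathered}
\Psi(u,l)=G(P(u,l))-\alpha(2-u-2l),\\
V(l)=\max_{0\le u\le2-2l}\Psi(u,l),\qquad e(l)=\Psi(2-2l,l).
\end{gathered}
\end{equation}
These functions are Lipschitz, with $V\ge e$, $V(1)=e(1)$ and $e(0)=0$.

\begin{proposition}\label{prop:reduce}
Suppose Proposition~\ref{prop:main} fails for $\alpha$. Then there are a profile $F$, a closed set $B\subset[0,1]$, and bounded nonnegative functions $m_0,\nu_0,\sigma_0$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $m_0(l)=\partial_lF(2,2,2,l)$, and $m_0\le2$ off $B$. Also $\partial_uF\ge\nu_0(u)$ where $v\le1+u/2$, and $\partial_vF\ge\sigma_0(v)$ where $v\ge1+u/2$.
\item We have $e'(l)=2\nu_0(2-2l)+\sigma_0(2-l)$.
\item For $l\in B$ there are $l_\delta\to l$ and $r_\delta=\delta^{o(1)}$ such that $\mathbb P(\operatorname{dist}(\omega,\Pi)\le r_\delta\delta^{l_\delta})\to0$, uniformly over affine planes $\Pi\subset\R^3$ depending on $x$ and $[\omega]_{l_\delta}$.
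\item If $\lambda(0)=0$ and
\begin{equation}\label{eq:lambda}
\lambda'(l)=\min\Bigl\{e'(l)+m_0(l)-3,\ \ 2\nu_0(2-2l),\ \ \tfrac12\bigl(e'(l)-1+\mathbf 1_B(l)\bigr)\Bigr\},
\end{equation}
then $\lambda(1)>2\gamma+V(0)$.
\end{enumerate}
\end{proposition}

The rest of this section proves Proposition~\ref{prop:reduce}.

\subsection{Networks of wave packets}

Fix an integer $J$. Enlarging $R$ by a bounded factor, assume that $R=K^{2J}$ with $K$ a large integer, and that $\mu$ is supported in $[0,R)^5$. Choose bump functions $0\le\chi\le1$ on $(1/2,4)$ and $\psi\ge0$ on $\R^3$, with $\chi=1$ on $[1,2]$ and $\sum_{k\in\Z^3}\psi(\cdot-k)^2=1$.

An \emph{index of level $i$}, where $0\le i\le J$, is a pair $q=(x_q,\omega_q)$ with
\[
\omega_q\in K^{-i}\Z^3,\qquad L_{\omega_q}x_q\in K^{2i}\Z\times cK^i\Z^3\times c\Z .
\]
Here $c$ is a small constant. Put
\[
\varphi_q(\xi,\omega)=C_0K^{3i/2}\chi(\xi)\psi(K^i(\omega-\omega_q))e^{-i\xi z_\omega(x_q)}.
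\]
Expand in Fourier series in $(\xi,\xi(\omega-\omega_q))$. For a suitable $C_0$, the indices with a fixed level and a fixed time $t_q$ satisfy $\sum_q\langle g,\varphi_q\rangle\varphi_q=\chi^2g$ for all $g\in L^2$. In particular they obey Bessel's inequality.

A \emph{block} $S$ of level $i$ consists of the indices with a given direction $\omega_S$ for which $L_{\omega_S}x_q$ lies in a given grid box of size $K^{2i+2}\times(K^{i+2})^3\times K^2$. Let $t(S)$ be the initial time of this box. Let $\mathcal Q(S)$ consist of the indices $q'$ of level $i+1$ with $t_{q'}=t(S)$, with $|\omega_{q'}-\omega_S|\le CK^{-i}$, and with $L_{\omega_S}x_{q'}$ in the $C$-fold dilate of the box. Each $q'$ belongs to $O(1)$ of the sets $\mathcal Q(S)$.

By symmetry, statements about one block reduce to $i=0$ and $\omega_S=0$. In that case, integration by parts shows that for $q\in S$ and $t_{q'}=t(S)$,
\begin{equation}\label{eq:kernel}
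|\langle\varphi_{q'},\varphi_q\rangle|\le C_NK^{-3/2}\bigl(1+K^{-1}|y_{\omega_{q'}}(x_q-x_{q'})|+|z_{\omega_{q'}}(x_q-x_{q'})|\bigr)^{-N}.
\end{equation}
Thus, at every level,
\begin{equation}\label{eq:step}
\langle g,\varphi_q\rangle=\sum_{q'\in\mathcal Q(S)}\langle\varphi_{q'},\varphi_q\rangle\langle g,\varphi_{q'}\rangle+O_N(K^{-N}\norm g_2)\qquad(q\in S).
\end{equation}

A block $T$ meeting $\mathcal Q(S)$ is a \emph{parent} of $S$, and $S$ is a \emph{child} of $T$. A block has $O(1)$ parents in each direction. A \emph{network} $\EE=(\EE_i)_{0\le i<J}$ consists of finite sets of child--parent pairs $(S,T)$, called edges, with $S$ of level $i$. A \emph{chain} is a sequence $(T_0,\dots,T_J)$ with $(T_i,T_{i+1})\in\EE_i$ for all $i$. Define
\[
A_ia(q)=\sum_{T:\,(S,T)\in\EE_i}\ \sum_{q'\in T\cap\mathcal Q(S)}\langle\varphi_{q'},\varphi_q\rangle a(q')\quad(q\in S),
\qquad A^\EE=A_0\cdots A_{J-1}.
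\]

We attach three degrees to $\EE_i$:
\begin{itemize}
\item $M_i$ is the largest number of parents of one block;
\item $N_i$ is the largest number of values of $t(S)$ among the children of one block;
\item $Y_i$ is the largest number of children of one block with a given value of $t(S)$.
\end{itemize}
A \emph{slab} of level $i$ is the $CK^{-i-1}$-neighborhood of an affine plane in $\R^3$. Level $i$ is \emph{narrow} if, for each $S$, the directions of its parents in $\EE_i$ lie in one slab. Otherwise it is \emph{broad}. At a narrow level, $M_i\lesssim K^2$.

\begin{lemma}\label{lem:three}
There are three norms on sequences, each comparable to the $\ell^2$ norm within a factor $K^{O(1)}$, in which $\norm{A_i}^2$ is bounded by $C_\eps K^\eps$ times, respectively,
\[
K^{-3}M_iN_iY_i,\qquad N_i,\qquad (N_iY_i)^{1/2}.
\]
At a narrow level the third bound improves by $K^{-1/2}$.
\end{lemma}

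\begin{proof}
On each block use, respectively, the $\ell^\infty$ norm, the maximum over $t$ of the $\ell^2$ norm on $\{t_q=t\}$, and the $\ell^4$ norm. Then take the $\ell^2$ sum over blocks.

By \eqref{eq:kernel}, $\norm{A_ia}_{\ell^\infty(S)}\lesssim K^{-3/2}\sum_T\norm a_{\ell^\infty(T)}$, where $T$ runs over the parents of $S$ in $\EE_i$. Cauchy--Schwarz gives the first bound.

By Bessel's inequality and its dual, the square of the second norm of $A_ia$ on $S$ is at most $\sum_T\norm a^2_{\ell^2(T\cap\mathcal Q(S))}$. Sum over $S$. Each index is counted $O(1)$ times, and at most $N_i$ time slices of each $T$ occur. This gives the second bound.

For the third, reduce to $i=0$. On $S$, the numbers $A_ia(q)$ are samples of a wave at separated points. Multiply this wave by a band-limited cutoff in $(t-t(S))/K^2$. Its packets have height $K^{-3/2}$ and volume $K^5$. Hence \eqref{eq:BD} with $n=5$ gives
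\[
\norm{A_ia}_{\ell^4(S)}^2\le C_\eps K^{1/2+\eps}K^{-3+5/2}\sum_T\norm a_{\ell^4(T\cap\mathcal Q(S))}^2 .
\]
At a narrow level we may assume by symmetry that the slab is $|\omega_3|\lesssim K^{-1}$. Freezing $y_3$, we can then use \eqref{eq:BD} with $n=4$, which removes the factor $K^{1/2}$. Finally, sum over the at most $N_iY_i$ children of each $T$ by Cauchy--Schwarz.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $K$ be large in terms of $J$, and let $\EE^0$ be a network with $A^{\EE^0}\ne0$. There are networks $\EE'\subset\EE\subset\EE^0$ with $\norm{A^{\EE^0}}_{2\to2}\le K^{O(1)}\norm{A^\EE}_{2\to2}$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\EE'$ is nonempty and each of its edges lies on a chain of $\EE'$;
\item every nonzero count in $\EE'$ of the three kinds above is comparable, with constants depending on $J$, to the corresponding degree $M_i,N_i,Y_i$ of $\EE$;
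\item if level $i$ of $\EE$ is broad, each block has at most $K^{-1/J}M_i$ parents in $\EE'_i$ with directions in any one slab.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\EE\subset\EE^0$ to maximize $\norm{A^\EE}/\Phi(\EE)$ among networks containing a chain, where
\[
\Phi(\EE)=K^{2\#\{\text{broad levels}\}/J}\prod_i(M_iN_iY_i)^{1/J}.
\]
This quantity lies between $1$ and $K^{O(1)}$ and does not increase when edges are removed. Let $\Lambda=(6J)^J$. Delete edges from $\EE$, for as long as possible, by the following rules.
\begin{enumerate}
\item If one of the three counts falls below $\Lambda^{-1}$ times the corresponding degree, delete all edges involved in that count.
\item At a broad level, if a block has more than $K^{-1/J}M_i$ parents in one slab, delete these edges.
\item Delete any edge that lies on no remaining chain.
\end{enumerate}
It suffices to show that something survives.

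Suppose not, and let $\mathsf D_i\subset\EE_i$ be the set deleted by the first two rules. Every chain of $\EE$ meets some $\mathsf D_i$. By telescoping, $A^\EE$ is a sum of $J$ operators of subnetworks, the $i$th of which has $\mathsf D_i$ at level $i$. Split $\mathsf D_i$ into three sets, in each of which one degree has dropped by a factor $\Lambda$, and, if the level is broad, at most $K^{1/J}$ narrow sets. Maximality gives
\[
\norm{A^\EE}\le J\bigl(3\Lambda^{-1/J}+K^{1/J}K^{-2/J}\bigr)\norm{A^\EE}<\norm{A^\EE},
\]
a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:reduce}}

Put $\delta=K^{-J}=R^{-1/2}$. The level $0$ expansion gives
\[
|Eg(x)|^2\lesssim\sum_{t_q=\lfloor t\rfloor}(1+|x-x_q|)^{-100}|\langle g,\varphi_q\rangle|^2 .
\]
Integrate in $\mu$ and pigeonhole the weights $\int(1+|x-x_q|)^{-100}\dd\mu$. Weights below $R^{-10}$ are negligible.

If Proposition~\ref{prop:main} fails, there is $\eps_0>0$ with the following property. For each $J$ there are arbitrarily large $K$, a bounded $\kappa\ge0$, and a set of level $0$ indices in $B(0,CR)$, with $O(\delta^{-\kappa}r^\alpha)$ points in each ball of radius $r\ge1$, on which
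\[
\sum|\langle g,\varphi_q\rangle|^2\ge\delta^{-2\gamma-\kappa-\eps_0}\norm g_2^2>0 .
\]
Let $\EE^0$ consist of the edges of all chains starting at blocks that meet this set. By \eqref{eq:step}, $\norm{A^{\EE^0}}^2\gtrsim\delta^{-2\gamma-\kappa-\eps_0}$.

Apply Lemma~\ref{lem:regular}, and choose a chain $(T_0,\dots,T_J)$ of $\EE'$ uniformly at random. Let $x$ be the center of $T_0$ divided by $K^{2J+2}$, and let $\omega$ be the direction of $T_J$. Then $T_i$ and the cell of shape $P(2-2i/J,i/J)$ determine each other up to $O_J(1)$ choices. By (a) and (b), each of the following conditional laws is equidistributed up to constants depending on $J$:
\begin{itemize}
\item $T_{i+1}$ given $T_0,\dots,T_i$, on about $M_i$ values;
\item $t(T_i)$ given $T_{i+1},\dots,T_J$, on about $N_i$ values;
\item $T_i$ given $t(T_i),T_{i+1},\dots,T_J$, on about $Y_i$ values.
\end{itemize}

Now let $J\to\infty$, with $K$ growing so fast that these constants and the loss from uniformization are below $K^{1/(2J)}$. Along a subsequence, $\kappa$ converges, and the sets $\{i/J:i\text{ broad}\}$ converge in the Hausdorff metric to a closed, possibly empty, set $B$. We may also assume that the sums of $\log_{1/\delta}M_i$, $\log_{1/\delta}N_i$ and $\log_{1/\delta}Y_i$ over $i<lJ$ converge to Lipschitz functions of $l$. Call their derivatives $m_0(l)$, $2\nu_0(2-2l)$ and $\sigma_0(2-l)$.

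This gives (ii) and the first sentence of (i). Put $u_i=2-2i/J$ and $v_i=2-i/J$. The entropy gained in passing from $(u_{i+1},v_{i+1},2,1)$ to $(u_i,v_{i+1},2,1)$ is $\log N_i$, and the entropy gained in passing on to $(u_i,v_i,2,1)$ is $\log Y_i$, up to negligible errors. The rest of (i) follows by applying \eqref{eq:sub} to each step before taking the limit.

Property (iii) follows from (c), with $l_\delta=i/J$ for a broad level $i$ and $r_\delta=1/K$. Here we use that $T_i$ determines $[\omega]_{l_\delta}$ up to $O(1)$ choices.

The ball condition gives $V(0)\le\kappa$. Divide $[0,1]$ into finitely many intervals, and use one of the norms of Lemma~\ref{lem:three} on each. A change of norm costs $K^{O(1)}=\delta^{-o(1)}$. Hence $2\gamma+\kappa+\eps_0$ is at most the sum of the integrals of the corresponding three expressions in \eqref{eq:lambda}. Taking the infimum over all such choices gives (iv). \qed

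\medskip
From now on we fix the objects of Proposition~\ref{prop:reduce} and seek a contradiction.

\section{Local inequalities for the profile}\label{sec:local}
\subsection{Regular points}

Call an interior point $(u,l)$ of the triangle $\{u,l\ge0,\ u+2l\le2\}$ \emph{regular} if $F$ is differentiable at $P(u,l)$ relative to $\mathcal A$. Denote the gradient there by $(\nu,\sigma,\zeta,m)$.

\begin{lemma}\label{lem:diff}
Almost every point is regular. Among regular points, $\nu(u,l)$ is nonincreasing in $l$, and $m(u,l)$ is nonincreasing in $u$. Moreover $m\ge m_0(l)$ and $\nu\ge\nu_0(u)$ almost everywhere.
\end{lemma}

\begin{proof}
For almost every $u$, the derivative $\partial_uF(u,q)$ exists for all rational $q$ with $(u,q)$ interior to $\mathcal A$. It is nonincreasing in $q$ by \eqref{eq:sub}. The curve $l\mapsto P(u,l)$ is increasing, and between any two of its points lies such a point $(u,q)$.

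Hence, for all but countably many $l$, we can enclose $P(u,l)$ between two such points at which the derivatives are arbitrarily close to a single number $\nu$. By \eqref{eq:sub} again, any increment of $F$ in the first variable within distance $h$ of $P(u,l)$ equals $\nu$ times its length, up to $o(h)$. The same argument applies to the last variable, using the increasing curves $u\mapsto P(u,l)$.

A nearby point $(u',v',w',l')\in\mathcal A$ can be joined inside $\mathcal A$ to $P(2v'-w',w'-v')$ by raising the first variable, lowering the last, and then lowering the first. So $F$ is differentiable at $P(u,l)$ provided also that $F\circ P$ is differentiable at $(u,l)$. This holds almost everywhere by Rademacher's theorem. The remaining claims follow from \eqref{eq:sub} and Proposition~\ref{prop:reduce}(i).
\end{proof}

\subsection{Relations between the four rates}

\begin{proposition}\label{prop:local}
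At a regular point $(u,l)$ the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\zeta\ge\Theta(\sigma,m)$.
\item If $m>0$ or $l\in B$, then $\zeta\ge\nu$.
\item If $\nu>0$, then $\zeta\ge m/3$ and $\sigma\ge\min\{\lceil m\rceil,m+\nu\}$.
\item If $l\in B$, then $\zeta\ge\sigma/3$. If also $\nu>0$, then $\sigma\ge2\nu+\min\{1,m+\nu\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Condition on the cell $C_{P(u,l)}$, using $l_\delta$ in place of $l$ if $l\in B$. Map the cell to unit size by $L_{\omega_0}$, a translation and a dilation compatible with \eqref{eq:L}, and magnify. We obtain a pair $(x,\omega)$ with
\begin{equation}\label{eq:affine}
\HH(C_{(a,b,c,k)})=\nu a+\sigma b+\zeta c+mk\qquad\text{on }\mathcal A\cap[0,1]^4.
\end{equation}
In particular $x$ is independent of $\omega$, the time $t$ is independent of $(\omega,y_\omega)$, and
\begin{equation}\label{eq:rates}
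\HH(t)=\nu,\qquad \HH(y\mid t)=\HH(y_\omega\mid\omega)=\sigma,\qquad \HH(z\mid t,y)=\HH(z_\omega\mid\omega)=\zeta .
\end{equation}
At resolution $\delta^c$ the same identities hold with a factor $c$. Lemma~\ref{lem:hyper}, applied conditionally on $t$, gives (a).

Let $Z=(\omega^0,\dots,\omega^{k-1})$ consist of $k\ge4$ further samples of $\omega$, drawn independently given $[x]_1$. The triple $(x,\omega,Z)$ is uniform with entropy $\HH(x)+(k+1)m$. So $x$, $\omega$ and $Z$ are independent, and they remain so after further uniformization. If $m>0$, then $|\omega^1-\omega^0|\ge\delta^{o(1)}$ with probability $1-o(1)$. Let $A$ be the matrix with rows $\omega^i-\omega^0$, $i=1,2,3$. If $l\in B$, then Proposition~\ref{prop:reduce}(iii) gives $|\det A|\ge\delta^{o(1)}$ with probability $1-o(1)$.

\emph{Lower bounds for $\zeta$.} With $\eta=\omega^1-\omega^0$ we have
\[
z_{\omega^1}=z_{\omega^0}-\eta\cdot y_{\omega^0}+\tfrac12t|\eta|^2 .
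\]
Under the hypothesis of (b), therefore, $Z$ and $(y_{\omega^0},z_{\omega^0},z_{\omega^1})$ determine $x$. Thus $\nu+\sigma+\zeta\le\sigma+2\zeta$, which is (b).

Given $t$ and $Z$, the four numbers $z_{\omega^0},\dots,z_{\omega^3}$ determine $Ay$ and $z_{\omega^0}$. Since $\HH(z_{\omega^0}\mid t,y,Z)=\zeta$, we get
\begin{equation}\label{eq:Ay}
\HH(Ay\mid t,Z)\le3\zeta .
\end{equation}
For $l\in B$ this says $\sigma\le3\zeta$.

Now let $\nu>0$, and let $(t',y')$ be an independent sample of $(t,y)$ given $(Z,\omega,y_\omega)$. Then $t'$ is independent of $(Z,\omega,t,y)$, and $|t'-t|\ge\delta^{o(1)}$ with probability $1-o(1)$. Also $y'-y=(t'-t)\omega+O(\delta)$. Hence
\begin{equation}\label{eq:bush}
\HH(Ay\mid t,Z)\ge\HH(Ay'\mid t',t,y,Z)=\HH(A\omega\mid Z).
\end{equation}
Both \eqref{eq:Ay} and \eqref{eq:bush} have versions at every resolution $\delta^c$. By uniformity they also hold when the four directions are selected from $Z$ by any rule. Thus $\HH([A\omega]_c\mid Z)\le3\zeta c$.

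Select the four directions that span the simplex of largest volume. An arbitrarily small random perturbation removes ties and degeneracies. By exchangeability, with probability $1-4/(k+1)$ this simplex is still the largest after $\omega$ is added to the list. In that event $\omega-\omega^0=A^{\mathsf T}\xi$ with $|\xi|\le2$.

Choose $c\in\{k^{-1},\dots,k^{-k}\}$ so that, with probability at least $1-3/k$, no singular value of $A$ lies in $(\delta^c,\delta^{c/k})$. On the intersection of these two events, the components of $\omega-\omega^0$ belonging to small singular values are $O(\delta^c)$. The other components are recovered from $[A\omega]_c$ with error $O(\delta^{c-c/k})$. So $\HH([A\omega]_c\mid Z)\ge(m-O(1/k))c$. Letting $k\to\infty$ gives $\zeta\ge m/3$.

\emph{Lower bounds for $\sigma$.} Assume $\nu>0$, and first suppose $l\in B$. Take $k=4$, discard the event that $\det A$ is small, and condition on $Z$. Apply $L_{\omega^0}$, and then apply one linear map to both $y$ and $\omega$, so that $\omega^0=0$ and $\omega^i=e_i$. The distortion is $\delta^{-o(1)}$. By \eqref{eq:rates}, $t$ is now independent of $y$, and also of each $y-te_i$. We claim that for $0\le b<b'\le1$,
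\begin{equation}\label{eq:coord}
\HH\bigl([y_i]_{b'}\ \big|\ t,\omega,[y]_b,([y_j]_{b'})_{j\ne i}\bigr)\ge\nu(b'-b).
\end{equation}
Condition on $[t]_b$, $[y]_b$ and $([y_j]_{b'})_{j\ne i}$, and work at resolution $\delta^{b'}$. Any two of $t$, $y_i$, $y_i-t$ determine the third. Therefore
\[
\HH(y_i-t)+\nu(b'-b)=\HH(t,y_i)\le\HH(y_i-t)+\HH(y_i).
\]
This gives \eqref{eq:coord}, since $t$, $\omega$ and $y$ are independent. If $l\notin B$ we skip this step.

Next we make the coordinates of $\omega$ regular. For $b<c$ let
\[
f_i(b,c)=\HH\bigl([(\omega_1,\dots,\omega_i)]_c\ \big|\ [\omega]_b\bigr).
\]
This is a superadditive function of the interval $[b,c]$, bounded by $3(c-b)$. The infimum of its sums over partitions of $[0,c]$ is a Lipschitz function $g_i(c)$. The defect $f_i(b,c)-g_i(c)+g_i(b)$ is nonnegative and superadditive, and its sum over a suitable partition, and over every refinement of it, is arbitrarily small. Hence there are intervals $[b,b+h]$ with $h\to0$ on which all defects are $o(h)$ and all $g_i$ are affine up to $o(h)$.

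Condition on $C_{(0,b,0,b)}$, rescale $y$ and $\omega$, and magnify again. The part of \eqref{eq:affine} involving $(t,y,\omega)$ is unchanged. Now $f_i(b,c)=(m_1+\dots+m_i)(c-b)$, where $m_i\in[0,1]$ and $\sum m_i=m$. Consequently
\[
\HH([\omega_i]_c\mid(\omega_j)_{j<i})\ge f_i(0,c)+f_{i-1}(c,1)-f_{i-1}(0,1)=m_ic .
\]

Let $\sigma_i=\HH(y_i\mid t,(y_j)_{j<i})$, so that $\sigma=\sum\sigma_i$. Condition on $(\omega_j,y_j-t\omega_j)_{j<i}$, and consider the point $(t,y_i)$ and the line $(\omega_i,y_i-t\omega_i)$. Their mutual information is at most $\sigma_i$, because $t$ is independent of $(\omega,y_\omega)$. If $m_i>0$, Lemma~\ref{lem:plane} gives
\begin{equation}\label{eq:sigmai}
\sigma_i\ge\min\{1,m_i+\nu\}.
\end{equation}
If all these minima equal $1$, then $\sigma\ge\lceil m\rceil$. Otherwise $\sigma\ge m+\nu$. This proves (c).

When $l\in B$, \eqref{eq:coord} gives $\sigma_i\ge\nu$, so \eqref{eq:sigmai} holds for all three $i$. If one of the minima equals $1$, then $\sigma\ge1+2\nu$. Otherwise $\sigma\ge m+3\nu$. This proves (d).
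\end{proof}

\section{Growth of the profile}\label{sec:growth}
\subsection{Windows}

Let $0\le l_*<l_*+h\le1$, and let $u_*$ attain the maximum defining $V(l_*+h)$. The \emph{window from $l_*$ to $l_*+h$} is obtained by replacing $F$ and $G$ with
\[
\frac{F(P(u_*,l_*)+hp)}h\qquad\text{and}\qquad
\frac{G(P(u_*,l_*)+hp)-V(l_*)-\alpha(2-u_*-2l_*-2h)}h
\]
for $p\in\mathcal A$, and $m_0(l)$ with $m_0(l_*+hl)$. Inside a window we keep the old letters. Property \eqref{eq:sub} and the results of Section~\ref{sec:local} are unchanged. Define
\[
\begin{gathered}
X(u)=G(P(u,0)),\qquad D=-X',\qquad \mm(l)=\int_0^lm_0,\\
\nu_1(u)=\partial_uF(u,1,2,1),\qquad \rho(v)=\frac{\mathrm d}{\mathrm dv}F(v,v,2,1).
\end{gathered}
\]
The definition of $V$ gives
\begin{equation}\label{eq:KT}
X(u)\le\alpha(2-u)\qquad(0\le u\le2).
\end{equation}
Pass from $P(0,1)$ to $(1,1,2,1)$, and then to $(2,2,2,1)$. Since $G(2,2,2,1)\le X(2)$, we obtain
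\begin{equation}\label{eq:window}
\frac{V(l_*+h)-V(l_*)}h=G(P(0,1))\le\int_0^1\nu_1+\int_1^2\rho+X(2).
\end{equation}

Call $l_*$ \emph{generic} if it is a Lebesgue point of $m_0$ and $(u,l_*)$ is regular for almost every $u$. In that case the rates on the base $l=0$ of the window satisfy, by \eqref{eq:sub},
\begin{equation}\label{eq:base}
D=\nu+\sigma+\zeta,\qquad \nu_1\le\nu,\qquad \rho\le\nu+\sigma\qquad\text{a.e.}
\end{equation}

The next lemma shows that entropy at one scale forces entropy at later scales.

\begin{lemma}\label{lem:fan}
The following hold in any window.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $1\le v<v'\le2$. If $F(v,v+\tau,2,1)-F(v,v,2,1)\ge\bar\sigma\tau$ for all small $\tau>0$, then
\[
\int_v^{v'}(D-\rho)\ge\int_0^{v'-v}\Theta(\bar\sigma,m_0(l))\dd l .
\]
\item Let $u'=u+a\le2$ and $a/2\le k\le\min\{a,1-u/2\}$. Suppose that for almost every $l<k$ the point $(u,l)$ is regular with $\nu>0$. Then
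\[
\int_u^{u'}D\ge\mm(k)+\tfrac23\mm(a/2)+F(u',u',u',k)-F(u,u+k,u',k).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), put $\phi(l)=F(v',v',v',l)-F(v,v,v+l,l)$. Then $\phi(0)=\int_v^{v'}D$, and $\phi(v'-v)\ge\int_v^{v'}\rho$ by \eqref{eq:sub}.

Fix a Lebesgue point $l\in(0,v'-v)$ of $m_0$ and a small $\tau<l$. Condition on the cell $(v,v,v+l,l)$, rescale it to unit size, and look at the next $\tau$ units of scale. At this resolution the terms of \eqref{eq:L} containing $t$ are negligible. So the point $\pt$ and the hyperplane $\ell$ of Lemma~\ref{lem:hyper} are the cells
\[
(v,v+\tau,v+l+\tau,l)\qquad\text{and}\qquad(v,v,v+l+\tau,l+\tau).
\]
By \eqref{eq:sub}, $\phi(l)-\phi(l+\tau)\ge\tau\,\II(\pt;\ell)\ge0$. Again by \eqref{eq:sub}, the hypotheses of Lemma~\ref{lem:hyper} hold with $\bar\sigma$ and any $m<m_0(l)$, once $\tau$ is small. Thus $-\phi'(l)\ge\Theta(\bar\sigma,m_0(l))$ almost everywhere, which proves (i).

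For (ii), put $\phi(l)=F(u',u',u',l)-F(u,u+l,\min\{u+2l,u'\},l)$, so that $\phi(0)=\int_u^{u'}D$. To increase $l$ by $\tau$, first raise the last variable in both terms. By \eqref{eq:sub} this does not increase $\phi$. Then raise the middle variables of the second term. If $l<a/2$, that term grows by $(\sigma+2\zeta)\tau+o(\tau)$, with the rates taken at $(u,l)$. If $l>a/2$, it grows by at least $\sigma\tau+o(\tau)$, by \eqref{eq:sub}. Proposition~\ref{prop:local}(c) gives $\sigma\ge m_0$ and $\zeta\ge m_0/3$. Now integrate over $[0,k]$.
\end{proof}

\subsection{Bounds for the growth of \texorpdfstring{$V$}{V}}

Let $A^*$ and $B^*$ be the essential closures of $\{m_0>0\}\cup B$ and of $B$. Put
\[
\widetilde m(l)=\operatorname*{ess\,inf}_um(u,l)-m_0(l)\ge0 .
\]

\begin{proposition}\label{prop:growth}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item $V'\le\alpha+1$ almost everywhere, and $V'\le\alpha-\widetilde m$ almost everywhere on $\{m_0>0\}\cup B$.
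\item $V'\le\alpha+1-\min\{m_0,2,5-\alpha\}$ almost everywhere on $\{m_0>1\}$.
\item For $0<h\le1-l$, the increment $V(l+h)-V(l)$ is at most $(2\alpha+5)h/3$ if $l\in A^*$, and at most $\alpha h$ if $l\in B^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
Almost everywhere,
\begin{equation}\label{eq:dPsi}
\partial_u\Psi=\alpha-\nu-\sigma-\zeta,\qquad \partial_l\Psi=2\alpha-\sigma-2\zeta-(m-m_0).
\end{equation}

(i) Along almost every line $u+l=\mathrm{const}$, the derivative of $\Psi$ with respect to $l$ is at most $\alpha+\nu-\zeta-\widetilde m$. These lines stay in the triangle as $l$ decreases. The claim follows from $\nu\le1$ and Proposition~\ref{prop:local}(b).

(ii) Let $l_1\in(0,1)$ be a Lebesgue point of $m_0$ at which $V$ is differentiable, and let $u_1$ attain $V(l_1)$. Fix $1<\bar m<\min\{m_0(l_1),2,5-\alpha\}$ and put
\[
\bar\nu=\min\{2-\bar m,\ (\alpha-\bar m)/3\}>0.
\]
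We show that $V'(l_1)\le\alpha+1-\bar m$.

Suppose first that $\{\nu>\bar\nu\}$ has positive measure in every neighborhood of $(u_1,l_1)$. By Lemma~\ref{lem:diff} there are $(u_n,l_n)\to(u_1,l_1)$ such that almost every $(u_n,l)$ with $l<l_n$ is regular and has $\nu>\bar\nu$. Where also $m_0(l)>\bar m$, Proposition~\ref{prop:local}(c) and (a) give $\sigma\ge\bar m+\bar\nu$ and $\zeta\ge\bar m+\bar\nu-1$. Hence
\[
\sigma+2\zeta\ge\min\{4,\alpha+2\bar m-2\}\ge\alpha+\bar m-1 .
\]
Integrate \eqref{eq:dPsi} in $l$ and let $n\to\infty$. This yields
\[
V(l_1)-V(l_1-h)\le\Psi(u_1,l_1)-\Psi(u_1,l_1-h)\le(\alpha+1-\bar m)h+o(h).
\]

Otherwise $\nu\le\bar\nu$ almost everywhere near $(u_1,l_1)$. Each point of $\mathcal A$ near $P(u_1,l_1)$ dominates a nearby point $P(u,l)$ with the same first coordinate. So for small $h$ we have $\partial_uF\le\bar\nu$ throughout the window from $l_1-h$ to $l_1$. In this window, $m_0>\bar m$ off a set of measure $o(1)$.

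Let $v_0$ be the infimum of the $v$ with $\rho(v)>1+2\bar\nu$, or $v_0=2$ if there are none. At each such $v$, Lemma~\ref{lem:fan}(i) applies with $\bar\sigma=1+\bar\nu$. Therefore
\[
\int_{v_0}^2\rho+X(2)\le X(v_0)-(\bar m+\bar\nu-1)(2-v_0)+o(1).
\]
By \eqref{eq:KT}, the right side of \eqref{eq:window} is at most
\[
(1+3\bar\nu)(v_0-1)+(\alpha+1-\bar m)(2-v_0)+o(1)\le\alpha+1-\bar m+o(1).
\]

(iii) By continuity we may assume that $l$ is generic and belongs to $\{m_0>0\}\cup B$, respectively to $B$. Work on the base of the window from $l$ to $l+h$.

In the first case Proposition~\ref{prop:local} gives $\nu\le\zeta$ and $\sigma\le\zeta+2$. By \eqref{eq:base}, $\rho\le(2D+2)/3$. The right side of \eqref{eq:window} is then at most
\[
\tfrac53+\tfrac23X(1)+\tfrac13X(2)\le\tfrac13(2\alpha+5).
\]
In the second case Proposition~\ref{prop:local}(b) and (d) give $5\nu\le D\le5\zeta$. So $\nu_1\le D/5$ and $\rho\le4D/5$, and the right side of \eqref{eq:window} is at most $\frac15X(0)+\frac35X(1)+\frac15X(2)\le\alpha$.
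\end{proof}

\section{The weighted inequality and the maximal estimate}\label{sec:proof}

For $0<\theta\le1$ put
\[
W_\theta(l)=\lambda(l)+\theta\bigl(V(l)-e(l)\bigr)-2\gamma l .
\]
This is nondecreasing in $\theta$, and $W_\theta(1)$ does not depend on $\theta$. Proposition~\ref{prop:reduce}(iv) says that
\begin{equation}\label{eq:bad}
W_\theta(1)>W_1(0).
\end{equation}
We contradict \eqref{eq:bad}, and this proves Proposition~\ref{prop:main}.

\subsection{The range \texorpdfstring{$2<\alpha\le3$}{2 < alpha <= 3}}\label{sec:low}

By \eqref{eq:lambda},
\begin{equation}\label{eq:W1}
W_1'\le V'+m_0-\alpha-1 .
\end{equation}
Proposition~\ref{prop:growth}(i) and (ii) show that $W_1'\le0$ almost everywhere on $\{m_0\le2\}$.

A Lipschitz function maps null sets, and the set where its derivative vanishes, to null sets. Take the last point $l_0$ at which $W_1$ assumes a typical value between $W_1(0)$ and $W_1(1)$. Then $l_0$ is generic, $W_1'(l_0)>0$, and
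\begin{equation}\label{eq:record}
m_0(l_0)>2,\qquad W_1(l)>W_1(l_0)\quad\text{for all }l>l_0.
\end{equation}
On the base of any window starting at $l_0$ we have $m>2$. Proposition~\ref{prop:local}(a) gives $\zeta\ge\min\{1,\sigma\}$ there, and (c) gives $\sigma\ge2+\nu$ when $\nu>0$. Thus
\begin{equation}\label{eq:strong}
\zeta\ge\min\{1,\nu+\sigma\},\qquad\text{and}\qquad D\ge3+2\nu\ \text{ if }\nu>0 .
\end{equation}

Define $\beta$ by $\alpha=4\beta+(5-4\beta)\gamma$. Explicitly,
\begin{equation}\label{eq:beta}
\beta=\frac12-\frac\gamma{4(1-\gamma)},\qquad\text{so that}\quad\frac14\le\beta\le\frac12-\frac\gamma4 .
\end{equation}

\begin{lemma}\label{lem:frostman}
We have $\int_{l_0}^{l_0+h}m_0\ge3\beta h$ for all $0\le h\le1-l_0$.
\end{lemma}

\begin{proof}
The inequality is strict for small $h>0$. If it ever fails, let $h>0$ be the first point of equality, and pass to the window from $l_0$ to $l_0+h$. There $\mm(l)\ge3\beta l$ for $l\le1$. We estimate the two integrals in \eqref{eq:window}.

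Let $I\subset[0,1]$ be the essential closure of $\{\nu_1>0\}$. By \eqref{eq:sub}, $\nu(u,l)\ge\nu_1(u)$ when $u+l\le1$. Lemma~\ref{lem:fan}(ii) with $k=a$, and continuity, give $\int_u^{u+a}D\ge4\beta a$ whenever $u\in I$ and $u+a\le1$. Combined with \eqref{eq:strong}, this shows that
\[
D\ge4\beta+(5-4\beta)\nu_1
\]
holds almost everywhere on $I$, and on average over each gap of $I$ to the right of $u_0=\min I$. Integrate over $[u_0,1]$ and use \eqref{eq:KT} at $u_0$. Since $5-4\beta\ge3$ and $X(1)\le\alpha$, we get
\begin{equation}\label{eq:T}
\int_0^1\nu_1\le\gamma+\tfrac13(\alpha-X(1)).
\end{equation}
This is trivial if $I$ is empty.

Next put $\zeta_*=D-\rho$ on $[1,2]$. By \eqref{eq:base} and \eqref{eq:strong}, $\zeta_*\ge\min\{1,\rho\}$. In particular $\rho\le3\zeta_*$ wherever $\rho\le3$. Let $I'$ be the essential closure of $\{\rho>3\}$, and let $v_0=\min I'$, with $v_0=2$ if $I'$ is empty.

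Where $\rho(v)>3$, Lemma~\ref{lem:fan}(i) applies with some $\bar\sigma>2$, because $\partial_uF\le1$. For such $\bar\sigma$ we have $\Theta(\bar\sigma,m_0)\ge m_0/3$. Hence $\int_v^{v'}\zeta_*\ge\beta(v'-v)$ for $v\in I'$ and $v<v'\le2$.

The function $\Xi=(1-\beta)\rho-(4-3\beta)\zeta_*$ is at most $-\beta$ where $3<\rho\le4$, and at most $-\zeta_*$ elsewhere. Treating $I'$ and its gaps separately, we find $\int_{v_0}^2\Xi\le-\beta(2-v_0)$. Now $4\rho-3D\le0$ on $[1,v_0]$, while $(5-4\beta)(4\rho-3D)=4\Xi+D$. By \eqref{eq:KT},
\[
(5-4\beta)\int_1^2(4\rho-3D)\le(\alpha-4\beta)(2-v_0)-X(2).
\]
Since $X(2)\le0$, it follows that
\begin{equation}\label{eq:S}
\int_1^2\rho+X(2)\le\tfrac34X(1)+\tfrac14\gamma .
\end{equation}

By \eqref{eq:T}, \eqref{eq:S} and \eqref{eq:beta}, the right side of \eqref{eq:window} is at most
\[
\tfrac34\alpha+\tfrac54\gamma\le\alpha+1-3\beta .
\]
Then \eqref{eq:W1} gives $W_1(l_0+h)\le W_1(l_0)$, contrary to \eqref{eq:record}.
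\end{proof}

Now pass to the window from $l_0$ to $1$, and rescale $\nu_0$, $\sigma_0$ and $\lambda-\lambda(l_0)$ with it. The lower bounds for $\partial_uF$ and $\partial_vF$ in Proposition~\ref{prop:reduce}(i) keep their form. Put
\[
r(l)=\bigl(3-m_0(l)-\sigma_0(2-l)\bigr)_+ .
\]
Then \eqref{eq:record} and the first two terms of \eqref{eq:lambda} give
\begin{equation}\label{eq:large}
\int_0^2\nu_0-\int_0^1r\ \ge\ \lambda(1)\ >\ 2\gamma-X(2)\ >\ 0 .
\end{equation}
Let $I$ be the essential closure of $\{\nu_0>0\}$, and let $u_0=\min I$. By continuity, the conclusion of Lemma~\ref{lem:fan}(ii) holds for all $u\in I$. As before, $D\ge4\beta+(5-4\beta)\nu_0$ almost everywhere on $I$.

Consider a gap $(u,u')$ of $I$ in $[u_0,2]$, of length $a$. If $a\le1-u/2$, then Lemmas~\ref{lem:fan}(ii) and~\ref{lem:frostman} give $\int_u^{u'}D\ge4\beta a$.

If $a>1-u/2$, take $k=1-u/2$ and $a'=2-u'$, so that $k-a'=(a-a')/2$. Move along the path $(2v-2,v,u',k)$ for $2-k\le v\le u'$. Proposition~\ref{prop:reduce}(i) gives
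\[
F(u',u',u',k)-F(u,u+k,u',k)\ge\int_{2-k}^{u'}\sigma_0\ge3(k-a')-\mm(k)+\mm(a')-\int_{a'}^kr .
\]
By the same two lemmas, and since $\beta\le1/2$,
\[
\int_u^{u'}D\ge\beta a+3\beta a'+\tfrac32(a-a')-\int_{a'}^kr\ge4\beta a-\int_{a'}^kr .
\]
The intervals $(a',k)$ arising from different gaps are disjoint, because $(2-k,2-a')\subset(u,u')$.

Summing over $I$ and its gaps, and using \eqref{eq:large} and $X(2)\le0$, we obtain
\[
\begin{aligned}
X(u_0)&\ge X(2)+4\beta(2-u_0)+(5-4\beta)\int_0^2\nu_0-\int_0^1r\\
&>4\beta(2-u_0)+2(5-4\beta)\gamma\ \ge\ \alpha(2-u_0).
\end{aligned}
\]
This contradicts \eqref{eq:KT}.

\subsection{The range \texorpdfstring{$3\le\alpha<4$}{3 <= alpha < 4}}

Let $l_A=\min(A^*\cup\{1\})$ and $l_B=\min(B^*\cup\{1\})$, so that $l_A\le l_B$. Take $\theta=3/4$ if $\alpha\le7/2$, and $\theta=1/2$ otherwise. We prove that
\begin{equation}\label{eq:phases}
W_1(l_A)\le W_1(0),\qquad W_\theta(l_B)\le W_\theta(l_A),\qquad W_{1/2}(1)\le W_{1/2}(l_B).
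\end{equation}
Together these contradict \eqref{eq:bad}. The first follows from \eqref{eq:W1} and Proposition~\ref{prop:growth}(i), since $m_0=0$ almost everywhere on $[0,l_A]$.

Almost every point of $[l_A,l_B]$ lies outside $B$, so $m_0\le2$ there. A convex combination of the first and third terms of \eqref{eq:lambda} gives
\[
W_\theta'\le\theta(V'-5)+(2\theta-1)m_0+4-\alpha .
\]
If $\alpha>7/2$, we need $V'\le2\alpha-3$ on average. This follows from Proposition~\ref{prop:growth}(iii) at $l_A$.

If $\alpha\le7/2$, we need $V'\le(4\alpha-1-2m_0)/3$ on average. Proposition~\ref{prop:growth} gives the following bounds, each of which is sufficient for $3\le\alpha\le7/2$:
\begin{itemize}
\item $V'\le(2\alpha+5)/3$ almost everywhere on $A^*\cap\{m_0=0\}$, and on average over each gap of $A^*$ in $[l_A,l_B]$;
\item $V'\le\alpha$ where $0<m_0\le1$;
\item $V'\le\max\{\alpha+1-m_0,\ 2\alpha-4\}$ where $1<m_0\le2$.
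\end{itemize}
This proves the second inequality in \eqref{eq:phases}.

For the third, note that
\[
2W_{1/2}'=(2\lambda'-e')+V'-(2\alpha-4).
\]
On a gap of $B^*$ in $[l_B,1]$ we have $2\lambda'-e'\le-1$, and $V'\le\alpha\le2\alpha-3$ on average by Proposition~\ref{prop:growth}(iii). On $B\cap\{m_0>2\}$ we have $2\lambda'\le e'$, and $V'\le2\alpha-4$ by Proposition~\ref{prop:growth}(ii). On the rest of $B$ we have $V'\le\alpha-\widetilde m$. So it remains to show that
\begin{equation}\label{eq:edge}
2\lambda'\le e'+\widetilde m-1\qquad\text{a.e. on }B\cap\{m_0\le2\}.
\end{equation}

Write $\nu_0$ for $\nu_0(2-2l)$. If $2\nu_0+m_0\le2$, then \eqref{eq:edge} follows by adding the first two terms of \eqref{eq:lambda}. Otherwise $\nu_0>0$ and $\nu_0+m_0>1$. Consider $e_\tau(l)=\Psi(2-\tau-2l,l)$. For almost every $\tau>0$, \eqref{eq:dPsi} gives
\[
e_\tau'+m-m_0=2\nu+\sigma,
\]
with the rates taken at $(2-\tau-2l,l)$. For $l\in B$ and $\nu>0$, Proposition~\ref{prop:local}(d) bounds the right side below by $4\nu+\min\{1,m_0+\nu\}$.

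Let $\tau\to0$. Then $e_\tau'\to e'$ weakly, and $m-m_0\to\widetilde m$ by Lemma~\ref{lem:diff}. Also $\nu\ge\nu_0(2-\tau-2l)$, and the right side converges to $\nu_0$ in $L^1$. On the set under consideration we conclude that
\[
e'+\widetilde m\ge4\nu_0+1\ge2\lambda'+1 .
\]
This is \eqref{eq:edge}, and the proof of Proposition~\ref{prop:main} is complete. \qed

\subsection{Passage to Sobolev data}\label{sec:sobolev}

The hypothesis of Proposition~\ref{prop:main} becomes weaker as $\alpha$ increases. Letting $\alpha\downarrow2$ extends the proposition to $0<\alpha\le2$ with exponent $0$. For $\alpha=4$ it holds with exponent $1$, by Plancherel's theorem and the boundedness of the frequency support. So it holds for all $0<\alpha\le4$ with exponent $\gamma_+=\max\{\gamma,0\}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f=\sum_{j\ge0}P_jf$ be an inhomogeneous Littlewood--Paley decomposition. For a measurable function $t(x)\in[0,1]$, the image of $\mu$ under $x\mapsto(x,t(x))$ gives mass at most $r^\alpha$ to each $r$-ball in $\R^5$. Dilate this measure by $R=2^j$, multiply it by $R^\alpha$, and apply Proposition~\ref{prop:main}. Since $t(x)$ is arbitrary,
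\begin{equation}\label{eq:dyadic}
\norm{\M P_jf}_{L^2(\mu)}^2\le C_\eps2^{j(4-\alpha+\gamma_++\eps)}\norm{P_jf}_{L^2}^2 .
\end{equation}
For $j=0$ this is Bernstein's inequality. The number $(4-\alpha+\gamma_+)/2$ is the threshold in the theorem. Summing in $j$ gives $\sum_j\norm{\M P_jf}_{L^2(\mu)}\lesssim\norm f_{H^s}$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:div} and~\ref{cor:cone}]
Let $\max\{6-4s,4-2s\}<\alpha\le4$. By \eqref{eq:dyadic}, the Borel set where $\sum_j\M P_jf=\infty$ is null for every translate of an $\alpha$-dimensional measure. By Frostman's lemma it has dimension at most $\alpha$. Outside this set, $\sum_jU(t)P_jf(x)$ converges uniformly for $t\in[0,1]$, so its sum is continuous in $t$. This proves Corollary~\ref{cor:div}.

By duality and Cauchy--Schwarz, the conical average in Corollary~\ref{cor:cone} is at most a constant times the supremum of $\int|U(Rt)f(Rx)|^2\dd\mu$ over $f$ with $\norm f_2=1$ and Fourier support in $\{1\le|\xi|\le2\}$. By Proposition~\ref{prop:main}, this supremum is $O(R^{-\alpha+\gamma_++\eps})$.
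\end{proof}

\appendix
\section{Sharpness of the threshold}\label{app}

The two examples below are standard; see \cite{BBCR,CHL}.

Let $f$ be a bump of height $1$ on $B(0,R^{-1})$, and let $\mu$ be $cR^{4-\alpha}$ times Lebesgue measure on this ball. Then $\norm{\M f}_{L^2(\mu)}\gtrsim R^{-\alpha/2}$ and $\norm f_{H^s}\lesssim R^{s-2}$. So $s\ge(4-\alpha)/2$ is necessary.

Now let $\alpha\ge2$, and let $\widehat f$ be the indicator function of $[R,2R]\times[-R^{1/2},R^{1/2}]^3$. Then $\norm f_{H^s}\sim R^{s+5/4}$, and $\M f\gtrsim R^{5/2}$ on a tube of length about $1$ and radius about $R^{-1/2}$. The uniform measure of mass $cR^{-(\alpha-1)/2}$ on this tube is $\alpha$-dimensional. So $s\ge(6-\alpha)/4$ is necessary.

\end{document}
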